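\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cPM}{\mathcal{PM}}
\newcommand{\sP}{\mathsf P}
\newcommand{\sff}{\mathsf f}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

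\begin{document}

\title[Singularities of Two-Phase Flows]
{Finite Time Singularities\\ for the Two-Phase Navier-Stokes Equations\\ with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the two-phase Navier-Stokes problem with surface tension in a bounded
three-dimensional domain, without external forces, has smooth solutions which become
singular in finite time. This holds for all positive densities, viscosities and surface
tensions. At the singular time the curvature of the interface blows up and its topology
changes. The initial data with this property are dense in the phase manifold in the sense
of the energy. The singularities are modelled on self-similar solutions of the two-phase
Stokes flow, which are obtained by desingularizing the union of a sphere and a plane.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
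\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let a bounded container $\Omega\subset\R^3$ with smooth boundary be filled with two
immiscible, incompressible Newtonian fluids. At time $t$ they occupy open sets $\Omega_1(t)$
and $\Omega_2(t)$, which meet along the closed surface $\Gamma(t)=\partial\Omega_1(t)\subset\Omega$.
We write $\nu$ for the unit normal pointing into the second fluid,
$H=-\dv_\Gamma\nu$ for the curvature, $V_\Gamma$ for the normal velocity, and $\jump{\phi}=\phi_2-\phi_1$
for the jump of $\phi$ across the interface. Velocity $u$, pressure $\pi$ and interface are subject to
\begin{equation}\label{NS}
\begin{aligned}
\rho(\partial_tu+(u|\nabla)u)-\dv S(u,\pi)=0,\quad \dv u&=0&&\text{in }\Omega\setminus\Gamma(t),\\
\jump u=0,\quad -\jump{S(u,\pi)\nu}=\sigma H\nu,\quad V_\Gamma&=(u|\nu)&&\text{on }\Gamma(t),\\
u&=0&&\text{on }\partial\Omega,\\
u(0)=u_0,\quad\Gamma(0)&=\Gamma_0 .
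\end{aligned}
\end{equation}
Here $S(u,\pi)=2\mu E(u)-\pi I$, and $E(u)$ is the symmetric part of $\nabla u$. In $\Omega_i(t)$ the density $\rho$ and the
viscosity $\mu$ take constant values $\rho_i,\mu_i>0$, and $\sigma>0$ is the surface tension.

Local solvability of \eqref{NS} is well understood; cf.\ \cite{De94,PS10,PS16}.
K\"ohne, Pr\"uss and Wilke \cite{KPW} proved that, for $p>5$, the problem generates a local semiflow on the
{\em phase manifold} $\cPM$. It consists of all pairs $(u,\Gamma)$ with $\Gamma\in W^{3-2/p}_p$ and
$u\in W_p^{2-2/p}(\Omega\setminus\Gamma)$, such that $u$ is continuous, solenoidal, zero on $\partial\Omega$,
and has continuous tangential stress. Solutions are smooth for $t>0$, so the value of $p$ is immaterial, and we take $p=6$.
For connected phases they showed that spheres are stable, and that a solution exists globally and
converges to an equilibrium, provided its norms stay bounded and the interfaces satisfy a uniform ball
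condition \cite[Theorem 7.1]{KPW}. This leaves the question whether a smooth solution can break down at all.
The same question is behind the theory of varifold solutions \cite{Ab07}, which are known to be
unique as long as a smooth solution exists \cite{FH20}.

The free surface of a single viscous fluid can run into itself while staying smooth
\cite{CCFGG,CS19,GG26}. With two fluids such a splash is impossible, as a Lipschitz velocity field on $\Omega$
generates a flow of homeomorphisms. The break-up of a viscous thread is described by similarity solutions
which were found by formal and numerical methods \cite{Eg93,LS98}. Collapsing cavities have been constructed
for one inviscid fluid \cite{LY26}, and blow-up in the interior of one viscous fluid has recently been
obtained by OpenAI with the help of a smooth external force; see \cite{LR26}.
We are not aware of a published proof of singularity formation for \eqref{NS}.

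Our main result, Theorem \ref{main}, shows that {\em for all values of $\rho_i,\mu_i,\sigma$ and in every container, problem \eqref{NS}
has solutions which become singular in finite time}. We attach a large number of small handles to an
arbitrary smooth interface, near an arbitrary point, and change the area and the velocity as little as we please.
At a finite time $t_*$ the handles collapse to a point, the curvature is at least of order $(t_*-t)^{-1}$,
and the genus of the interface drops. The velocity grows at most logarithmically.
In particular, such solutions start arbitrarily close, in the sense of the energy, to the stable equilibria of \cite{KPW}.
The construction adjusts finitely many parameters in the data. We expect these singularities to be unstable,
and we make no claim about the break-up of threads or about two space dimensions.

The mechanism is the following. A sphere and a plane through it divide space into four regions, which we
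fill alternately with the two fluids. This configuration is at rest, and the two bounded cells are under excess pressure.
Now replace the circle of intersection by $N$ periods of Scherk's minimal surface. Then each cell
communicates through $N$ small holes with the outer region containing the same fluid, and drains at a rate
of order $N^{-2}$. For a suitable angle between sphere and plane both cells lose volume at the same relative
rate, and the configuration shrinks without changing its shape. This leads to exact self-similar solutions of the
two-phase Stokes flow, for every ratio of the viscosities; see Theorem \ref{profile}.

Desingularization by Scherk surfaces is due to Kapouleas \cite{Ka97}. For the mean curvature flow, self-shrinkers
resembling a sphere and a plane were predicted by Ilmanen, and constructed by Kapouleas, Kleene and M{\o}ller \cite{KKM}
and by Nguyen \cite{Ng14}. There the sphere shrinks by itself. Here the flow is nonlocal and preserves volume, and the motion is caused
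entirely by the leak. The profiles are constructed in Sections \ref{s:glue} and \ref{s:profile}.
In Sections \ref{s:trafo}--\ref{s:main} we insert them into a closed interface and restore inertia.
The removal of finitely many unstable modes by a topological argument is a well-known idea \cite{BK94,MZ97},
which has been used for conical shrinkers of geometric flows in \cite{LZ24,St22}. Inertia is controlled
by an energy estimate for the acceleration in the spirit of Hoff \cite{Ho95}.
Estimates for transmission problems and a continuation criterion are collected in the appendix.

The substitution $(u,\pi)(t,x)=\sigma(\tilde u,\tilde\pi)(\sigma t,x)$ replaces $(\rho,\sigma)$ by $(\sigma\rho,1)$, so we assume $\sigma=1$
in all proofs. We write $y=(y',y_3)$, denote the tangential projection by $\cP$, and put $\chi_R(y)=\chi(|y|/R)$, where $\chi$ is a fixed smooth function
with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[3/2,\infty)$. Norms of functions in the bulk are taken in the two phases separately.

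%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Desingularization of a Sphere and a Plane}\label{s:glue}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The Initial Surfaces}
For $\alpha\in(0,\pi/2)$, Scherk's surface $\cS_\alpha$ is the zero set of
$$\Phi_\alpha(\xi,\zeta)=\cos^2\alpha\,\cosh\frac{\xi_1}{\cos\alpha}-\sin^2\alpha\,\cosh\frac{\xi_2}{\sin\alpha}-\cos\zeta,
\qquad(\xi,\zeta)\in\R^2\times\R;$$
cf.\ \cite{Ka97}. It is an embedded minimal surface. Its four wings are graphs over the half-planes
$\{\xi=s(\pm\cos\alpha,\pm\sin\alpha),\ s\ge s_0\}$ of functions which are constant up to $O(e^{-s})$, with all derivatives.
The Gauss map sends the quotient of $\cS_\alpha$ by its period conformally onto a sphere with four points removed.
Fluid 1 fills $\{\Phi_\alpha>0\}$. This set consists of two wedges of opening $2\alpha$, joined by one {\em hole} per period in
the plane $\xi_1=0$. The holes of fluid 2 lie in the plane $\xi_2=0$. The substitution
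$(\alpha,\xi_1,\xi_2,\zeta)\mapsto(\pi/2-\alpha,\xi_2,\xi_1,\zeta+\pi)$ interchanges the fluids.

Let $\TT$ be the unit circle in the plane $y_3=0$, and consider the sphere through $\TT$ with centre $-\cot(2\alpha)e_3$.
The circle cuts the union of sphere and plane into the upper cap $\Sigma^+$, the disc $\Sigma^0$, the lower cap $\Sigma^-$,
and the outer part $\Sigma^\infty$ of the plane. We put fluid 1 into the upper part of the ball and into the lower half-space outside the ball,
and fluid 2 into the rest. The upper and lower parts of the ball have volumes $m_1$ and $m_2$.
Near $\TT$ we use the polar angle $\zeta$ and coordinates $\xi$ in the meridian planes. The latter are chosen orthonormal on $\TT$, smooth in $\alpha$, and such that
the pieces $\Sigma^j$ are given by $\xi=s(\pm\cos\alpha,\pm\sin\alpha)$, with $s$ the arc length.

Let $\tau=1/N$ for a large integer $N$. The {\em initial surface} $\Sigma_\alpha$ equals $\tau\cS_\alpha$ in these coordinates for $|\xi|\le c_0$,
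where $c_0$ is small and independent of $N$. For $c_0\le s\le2c_0$ we cut off the functions describing the wings, and beyond that
$\Sigma_\alpha$ coincides with the $\Sigma^j$. It is embedded, has one end and Euler characteristic $3-2N$, hence genus $N-1$.
It is invariant under the group generated by $\zeta\mapsto\zeta+2\pi\tau$ and $\zeta\mapsto-\zeta$.
{\em In this section and the next, all functions and vector fields have this symmetry.}
The parameters of the construction are the angle $\alpha$ and a shrinking rate $\kappa$, with
$$\alpha\in[\alpha_0,\pi/2-\alpha_0],\qquad\kappa=\lambda\tau^2,\qquad\lambda\in[1/K,K].$$
The numbers $\alpha_0$, $K$ and $N$ will be fixed in this order. Unless stated otherwise, constants may depend on
$\mu_i,\alpha_0,K$, but not on $N$. We set $\ell=\log N$ and fix $M=M(\alpha_0)$ such that all the spheres lie in $B_{M/2}$.

At the scale $d(y)=(\tau^2+\dist(y,\TT)^2)^{1/2}$ the surfaces $\Sigma_\alpha$ have uniformly bounded geometry.
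Fix $k=10$ and a small $c>0$, and define
$$|f|_{j,\beta}=\sup_y\,d(y)^{-\beta}\,\big|f(y+d(y)\,\cdot\,)\big|_{C^{j,1/2}(B_c)},$$
for functions on a surface or in the bulk. If $d(y)$ is replaced by $1+|y|$ we write $|f|'_{j,\beta}$.
Pointwise $O$-symbols refer to these local norms. As $\cS_\alpha$ depends smoothly on $\alpha$, we may identify
the surfaces $\Sigma_\alpha$ with each other in such a way that the norms are uniformly equivalent.

For $s\ge s_0\tau$ we identify the four sheets of $\Sigma_\alpha$ with the $\Sigma^j$. Let $\psi^j$ be a cut-off function
of $s/\tau$ which is supported in the sheet $\Sigma^j$ and equals one there for $s\ge2s_0\tau$. A unit pressure in the upper or lower cell produces
the pressure jump
$$\psi_1=-\psi^+-\psi^0\quad\text{or}\quad\psi_2=\psi^-+\psi^0,$$
respectively. The curvature of $\Sigma_\alpha$ is bounded, since $\cS_\alpha$ is minimal, and on the sheets it differs from that of $\Sigma^j$ by
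$O(e^{-d/2\tau}+\tau)$. Let $\cJ=\Delta_{\Sigma_\alpha}+|L_{\Sigma_\alpha}|^2$ be the Jacobi operator, $L$ denoting the curvature tensor.
If $|w|_{k+2,1}$ is small, the normal graph of $w$ over $\Sigma_\alpha$ is embedded, and its curvature $H(w)$ satisfies
\begin{equation}\label{curv}
|H(w)-p_\alpha(\psi_1+\psi_2)-\cJ w|_{k,-1}\le C(\tau+|w|_{k+2,1}^2),\qquad p_\alpha:=2\sin2\alpha .
\end{equation}
In the same way we compare $\cJ$ with the Jacobi operators $\cJ^j$ of $\Sigma^j$ and $\cJ_\tau$ of $\tau\cS_\alpha$.
Where $w=O(d)$ we have
\begin{equation}\label{compare}
(\cJ-\cJ^j)w=O\big((e^{-d/2\tau}+\tau)/d\big),\qquad(\cJ-\cJ_\tau)w=O(1),
\end{equation}
on the sheets and near $\TT$, respectively.

\subsection{The Far Field}
Let $\Lambda=(-\Delta)^{1/2}$ on $\R^2$ and $\bar\mu=2(\mu_1+\mu_2)$. The Riesz transforms $R=\nabla\Lambda^{-1}$ are bounded for
$|\cdot|'_{k,\beta}$ if $-2<\beta<0$, and we read $\Lambda V$ as $-(R|\nabla V)$.
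If $\phi$ is the harmonic extension of $V$ to both half-spaces, then
\begin{equation}\label{flatflow}
U^\flat[V]=\phi e_3-y_3\nabla\phi,\qquad P^\flat[V]=-2\mu\partial_3\phi
\end{equation}
solves the Stokes equations. On the plane it satisfies $U^\flat=Ve_3$, $E(U^\flat)=0$ and $\jump{P^\flat}=\bar\mu\Lambda V$. Moreover,
$|(\nabla U^\flat,P^\flat)|'_{k,\beta}\le C|\nabla V|'_{k,\beta}$ for $-2<\beta<0$.
The graph of a function $h$, shrinking homothetically at rate $\kappa$, has vertical velocity
$$V[h]=\kappa\big((y|\nabla h)-h\big).$$
So the linearized problem far from the sphere is the following one.

\begin{lemma}\label{far}
For $|g|'_{k,-1}\le1$ the equation $\Delta h-\bar\mu\Lambda V[h]=g$ on $\R^2$ has a solution, linear in $g$, with $h(0)=0$, $\nabla h(0)=0$ and
$$|\nabla^2h|'_{k,-1}+|\nabla V[h]|'_{k,-1}\le C,\qquad|\nabla h|\le C\ell .$$
\end{lemma}

\begin{proof}
Put $\kappa'=\bar\mu\kappa$, $G=-Rg$ and $G_s=s^{-1}G(\cdot/s)$. Then $|G_s|'_{k,-1}\le C$ for $s\ge1$. Define
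$$\omega=\int_0^\infty\Psi(\cdot,z,1+\kappa'z)\,dz,\qquad\Psi(\cdot,z,s)=\nabla e^{-z\Lambda}G_s .$$
To estimate $\omega$ near a point with $1+|y|=r$, consider first the part of $G_s$ located within distance $r/2$ of $y$, and $z\le r$.
Here we use, after scaling, the Schauder estimate $|\int_0^1\nabla e^{-z\Lambda}f_z\,dz|_{C^{k,1/2}}\le C\sup_z|f_z|_{C^{k,1/2}}$.
By the bounds for the Poisson kernel, the $j$-th derivatives of the rest of the integrand are $O((z+r)^{-2-j})$.
Hence $|\omega|'_{k,-1}\le C$. Since $G$ is a gradient, $\omega=\nabla^2h$ with $h(0)=0$, $\nabla h(0)=0$.

The function $\Psi$ is homogeneous of degree $-2$ in $(y,z,s)$. Along $s=1+\kappa'z$ this gives
$\frac d{dz}(s\Psi)=-(\Lambda+\kappa'(y|\nabla)+\kappa')\Psi$, and therefore
$(\Lambda+\kappa'(y|\nabla)+\kappa')\omega=\nabla G$. This says that $\bar\mu\nabla V[h]-R(\Delta h-g)$ is a constant vector, which is zero by symmetry.
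The equation and the bound for $\nabla V[h]$ follow. Finally,
$|(y|\nabla)\nabla h|=\kappa^{-1}|\nabla V[h]|\le C\min\{|y|,1,1/(\kappa|y|)\}$, and we integrate along rays.
\end{proof}

\subsection{The Linear Problem on the Initial Surfaces}
On Scherk's surface we need the following known fact.

\begin{lemma}\label{scherk}
Let $\hat g=O(e^{-|\xi|/4})$ in $C^{k,1/2}(\cS_\alpha)$ be even and $2\pi$-periodic in $\zeta$. Then the Jacobi equation on $\cS_\alpha$
with right-hand side $\hat g$ has a solution $\hat w$ with the same symmetries, which equals $A_j+B_js+O(e^{-s/4})$ in $C^{k+2,1/2}$ on the $j$-th wing.
It can be chosen to depend linearly and boundedly on $\hat g$, and continuously on $\alpha$.
\end{lemma}

\begin{proof}
The quotient surface has cylindrical ends, on which the indicial roots are the integers, zero being double. By \cite{LM85}, the Jacobi operator
is Fredholm on functions of order $e^{|\xi|/4}$, its cokernel consists of decaying Jacobi fields, and the solutions for our data have the stated expansion.
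The Gauss map turns a bounded Jacobi field into a solution of $\Delta_{S^2}w+2w=0$, so it has the form $(\nu|e)$.
If it decays, $e$ is parallel to the $\zeta$-axis, and then it is odd in $\zeta$. So the operator is surjective on even functions.
Local right inverses are patched by a partition of unity in $\alpha$.
\end{proof}

For a function $w$ on $\Sigma_\alpha$ we regard $h_w=(1-\chi_M)w$ as a function on $\R^2$, and set
$$V_w=V[h_w],\qquad\|w\|=|w|_{k+2,1}+|\nabla V_w|'_{k,-1},\qquad\cL w=\cJ w-(1-\chi_{3M})\bar\mu\Lambda V_w .$$

\begin{proposition}\label{rightinv}
For large $N$ there is a linear map $g\mapsto(w,a_1,a_2)$, with $a_i\in\R$, such that
$$\cL w=g+a_1\psi_1+a_2\psi_2,\qquad\|w\|+|a_1|+|a_2|\le C\ell\,|g|_{k,-1}.$$
\end{proposition}

\begin{proof}
Let $|g|_{k,-1}\le1$. It is enough to solve the equation up to an error of norm $O(\tau\ell^2)$, and to sum a Neumann series.

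\smallskip\noindent{\bf Step 1.}
Let $h$ be given by Lemma \ref{far} for the datum $(1-\chi_M)g$, and let $w=(1-\chi_M)h$. The function $V[h]-V_w$ is compactly supported and of size $O(\kappa)$.
Hence, up to an error $O(\kappa)$, the function $g-\cL w$ is supported in $B_{5M}$ and has bounded norm. So we may assume that $g$ is supported in $B_{5M}$.
The function $w$ constructed below is then harmonic outside $B_{5M}$, with $\nabla^2w=O(\ell|y|^{-2})$. Thus $|\nabla V_w|'_{k,-1}\le C\kappa\ell$,
and we may replace $\cL$ by $\cJ$.

\smallskip\noindent{\bf Step 2.}
Let $f$ be a rotationally symmetric function on $\Sigma^j$, and prescribe constant Cauchy data on $\TT$. For $j\in\{+,0,-\}$ there are a unique constant $c_j$ and a unique
rotationally symmetric solution of
\begin{equation}\label{ode}
\cJ^jw=f+c_j
\end{equation}
which has these data and is regular on the axis. Indeed, for $f=0$ the regular solutions are spanned by $1$ and $y_3$ on the caps, and by $1$ and $|y|^2$ on the disc,
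and their Cauchy data are linearly independent. On $\Sigma^\infty$ we solve the initial value problem with $c_\infty=0$.

Apply this, with zero Cauchy data, to the rotational mean of $\psi^jg$. Since this is $O(1/d)$, we get $|c_j|\le C\ell$ and a solution of order $d\log(2d/\tau)$ in $B_{6M}$.
The remaining part of $\psi^jg$ contains only angular frequencies $\ge N$, and has $L_2$-norm $O(\tau^{-1/2})$. On such functions the Dirichlet problem for $\cJ^j$ is
coercive, and its solution has norm $O(\tau^{3/2})$ in $L_2(B_{6M})$. A ball of radius $cd\le1$ has at least $c/d$ disjoint rotated copies,
so by Schauder estimates this solution is $O(d+\tau^{3/2}d^{-1/2})=O(d)$.
Let $w^j$ be the sum of both parts. By \eqref{compare},
$$\cJ\sum\psi^jw^j=g+\sum c_j\psi^j-g'+g'',$$
where $|g''|_{k,-1}\le C\tau\ell$, and $g'=O(\tau^{-1}e^{-d/3\tau})$ is supported in $|\xi|\le c_0$.

\smallskip\noindent{\bf Step 3.}
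Apply Lemma \ref{scherk} to $\hat g=\tau g'(\tau\,\cdot)$, and write
$\tau\hat w(\cdot/\tau)=\sum\psi^j(\tau A_j+B_js)+w_e$. Let $(\hat w^j,\hat c_j)$ solve \eqref{ode} with $f=0$ and Cauchy data $(\tau A_j,B_j)$, and set
$$w'=\sum\psi^j\hat w^j+\chi_{c_0}(\xi)w_e .$$
Near $\TT$ we have $w'-\tau\hat w(\cdot/\tau)=O(d^2)$. So the function $\cJ w'-g'-\sum\hat c_j\psi^j$ is $O(1)$ by the second part of \eqref{compare},
and it is $O((e^{-d/4\tau}+\tau)/d)$ by the first. We use the former bound for $d\le4\tau\ell$ and the latter elsewhere, and find that its norm is $O(\tau\ell)$.

\smallskip\noindent{\bf Step 4.}
We have now solved the equation modulo a sum $\sum c_j\psi^j$ with $|c_j|\le C\ell$. This sum is a combination of $\psi_1,\psi_2$ if and only if $c_0=c_++c_-$.
Carry out Step 3 with $g'=0$, taking for $\hat w$ the Jacobi field of the rotations about the $\zeta$-axis. Up to $O(\tau)$, its Cauchy data are those of a
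rotation of all four sheets about $\TT$. The corresponding solution on the disc is $\pm(1-|y|^2)/2$. On the two caps it is one and the same multiple of $y_3$, if referred
to the outer normal of the sphere. As $\nu$ is the outer normal on $\Sigma^+$ and the inner normal on $\Sigma^-$, we get
$\hat c_0-\hat c_+-\hat c_-=\pm2+O(\tau)$. Adding a multiple of size $O(\ell)$ of this function completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Self-Similar Stokes Flows}\label{s:profile}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The surfaces $\kappa|t|\Sigma$, $t<0$, together with the velocity $U(x/(\kappa|t|))$, solve the equations in \eqref{NS} on $\R^3$ with $\rho=0$ and $\sigma=1$, if
\begin{equation}\label{ss1}
\begin{aligned}
\dv S(U,P)=0,\quad\dv U&=0&&\text{in }\R^3\setminus\Sigma,\\
\jump U=0,\quad\cP\jump{S(U,P)\nu}=0,\quad(U+\kappa y|\nu)&=0&&\text{on }\Sigma,
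\end{aligned}
\end{equation}
and
\begin{equation}\label{ss2}
-(\jump{S(U,P)\nu}|\nu)=H\quad\text{on }\Sigma .
\end{equation}

\begin{theorem}\label{profile}
Let $\mu_1,\mu_2>0$. There is $N_0=N_0(\mu_1,\mu_2)$ such that for each $N\ge N_0$ problem \eqref{ss1}, \eqref{ss2} with $\kappa=1$ has a solution $(\Sigma,U,P)$
with the following properties.\\
(a) $\Sigma$ is a connected, properly embedded $C^{12}$-surface of genus $N-1$.\\
(b) Outside $B_{1/2}$ it is the graph of a function $h$ with $|\nabla h|\le N^{-2/3}$ and $|\nabla^jh|\le C_N|y|^{1-j}$ for $j\le12$. This graph is asymptotic to a cone.\\
(c) $|\nabla^j(\nabla U,P)|\le C_N(1+|y|)^{-1-j}$ for $j\le10$, and the horizontal part $U'$ of $U$ is bounded.
\end{theorem}

For the proof we first solve \eqref{ss1} on a given surface and compute the normal stress. Let $\|w\|\le\delta:=C\tau^{3/4}\ell$,
let $\Gamma$ be the normal graph of $w$ over $\Sigma_\alpha$, and let $G_1,G_2$ be its two sides.

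\begin{proposition}\label{stress}
If $\alpha_0=\alpha_0(\mu_1,\mu_2)$ is small and $N$ is large, then \eqref{ss1} has a solution $(U,P)$ for the surface $\Gamma$, with
$|(\nabla U,P)|_{k,-1}<\infty$. There are numbers $p_1,p_2$ such that the following holds for $g_\Gamma=-(\jump{S(U,P)\nu}|\nu)$ and $\bar p=(m_1p_1+m_2p_2)/(m_1+m_2)$.\\
(a) $|g_\Gamma-p_1\psi_1-p_2\psi_2-(1-\chi_{3M})\bar\mu\Lambda V_w|_{k,-1}\le C\tau\ell$.\\
(b) $C_0^{-1}\lambda\le\bar p\le C_0\lambda$, where $C_0$ does not depend on $K$.\\
(c) $p_2-p_1\ge\bar p/2$ for $\alpha=\alpha_0$, and $p_1-p_2\ge\bar p/2$ for $\alpha=\pi/2-\alpha_0$.
\end{proposition}

The proof occupies the next three subsections. In it, $o(1)$ refers to $N\to\infty$ with $\alpha_0,K$ fixed, and $C_\mu$ denotes constants which depend only on $\mu_1,\mu_2$.

\subsection{The Exterior Flow}
We begin with \eqref{ss1} for the graph of $h=h_w$ over the whole plane. The kinematic condition reads $U_3=V_w+(U'|\nabla h)$.
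Flatten the graph by the map $y\mapsto y+\chi(|y_3|(1+|y'|^2)^{-1/2})h(y')e_3$. By symmetry the mean of $U'$ over each sphere $|y|=r$ vanishes, hence
$|U'|'_{k+1,0}\le C|\nabla U|'_{k,-1}$. So the transformed problem differs from the flat one by operators of norm $O(\delta)$, if $(\nabla U,P)$,
the stress and divergence data, and the gradient of the boundary value of $U_3$ are measured in $|\cdot|'_{k,-1}$.
In these norms the flat problem is uniquely solvable, by \eqref{flatflow}, Lemma \ref{weighted} and \eqref{schauder}.
A Neumann series yields a solution $(U^\infty,P^\infty)$ with
\begin{equation}\label{ext}
|(\nabla U^\infty,P^\infty)-(\nabla U^\flat[V_w],P^\flat[V_w])|'_{k,-1}\le C\delta^2
\end{equation}
in the flattened coordinates. We have $|\nabla V_w|'_{k,-1}\le\delta$, and also $|\nabla V_w|'_{k,0}\le C\kappa\delta$, since $\nabla V_w=\kappa(y|\nabla)\nabla h$.
Hence $|\nabla V_w|'_{k,-1/2}\le C\tau\delta$. As $U^\infty(0)=0$, it follows that $U^\infty$, $P^\infty$ and $\Lambda V_w$ are $O(\tau^{5/4})$ in $B_{6M}$. Set
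$$\tilde U=-\kappa\chi_{2M}\,y+(1-\chi_{2M})U^\infty,\qquad\tilde P=(1-\chi_{2M})P^\infty,\qquad f_d=-\dv\tilde U .$$
Then $\tilde U$ satisfies the kinematic condition on $\Gamma$. The function $f_d=O(\tau^{5/4})$ is supported in $B_{3M}$, and equals $3\kappa$ in $B_{2M}$.
We look for the solution in the form $(U,P)=(\tilde U+Z,\tilde P+Q)$, with $Q\in L_2(\R^3)$ and $Z$ in the space $\mathcal V$ of fields in $\dot H^1(\R^3)\subset L_6(\R^3)$ which are tangent to $\Gamma$. The equations are
\begin{equation}\label{Zeq}
\dv Z=f_d,\qquad\int S(Z,Q):\nabla\phi=-\int S(\tilde U,\tilde P):\nabla(\chi_{3M}\phi),\quad\phi\in\mathcal V .
\end{equation}
The last integral is $O(\tau^{5/4})|\nabla\phi|_{L_2}$.

\subsection{The Flow Through the Holes}
The $N$ holes cut a bounded {\em cell} $D_i$ of volume $m_i+o(1)$ out of $G_i$. Fix a smooth function $\omega_i\ge0$ with integral one, supported well inside $D_i$,
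independent of $N$ and continuous in $\alpha$. We claim that there are fields $\phi_i\in\dot H^1$, supported in $G_i$, with
\begin{equation}\label{channel}
\dv\phi_i=\omega_i,\quad\tau|\nabla\phi_i|_{L_2}\le C(\alpha_0),\qquad
\tau|\nabla\phi_1|_{L_2}\le\frac{C_\mu}{\alpha^{3/2}|\log\alpha|}\quad\text{if }\alpha=\alpha_0 .
\end{equation}
Let $\alpha=\alpha_0$ and $l(\xi_1)=\frac12\sin\alpha\,(|\log\alpha|+(1+\xi_1^2)^{1/2})$. In the channel $|\xi_2|\le l(\xi_1)$, $\cos\zeta\le0$, we have
$\sin^2\alpha\cosh(\xi_2/\sin\alpha)\le2\alpha^{3/2}e^{|\xi_1|/2}$, and therefore $\Phi_\alpha>0$.
The channel carries the solenoidal field $\eta(\zeta)\nabla_\xi^\perp\Psi(\xi_2/l(\xi_1))$, where $\Psi$ increases from $0$ to $1$ on $[-1,1]$ and $\eta$ is a fixed periodic bump.
This field has unit flux, and its Dirichlet integral per period is at most $C\int l^{-3}d\xi_1\le C\alpha^{-3}|\log\alpha|^{-2}$, with an absolute constant.
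Dilate it by $\tau$, multiply by $\tau^{-1}$, and divide by the Jacobian of the coordinates $(\xi,\zeta)$.
Near $\TT$ we obtain a solenoidal field with total flux one, supported at distance $\ge cd$ from $\Sigma_\alpha$, hence in $G_1$.
At distance $c_0$ from $\TT$ this field is of size $O(1)$. So it can be continued with bounded Dirichlet integral to the support of $\omega_1$ on one side, and to infinity on the other.
For general $\alpha$ we use a channel $|\xi_2|\le c(1+\xi_1^2)^{1/2}$, $|\zeta-\pi|\le c$, and similarly for $i=2$. This proves \eqref{channel}.

Each point $y$ of $D_i$, or of $(G_i\setminus D_i)\cap B_{6M}$, can be joined to a fixed interior point by a path which leaves the neighbourhood of $\TT$ through the adjacent wedge.
After arc length $s$, such a path has distance $\ge cs$ from the boundary, and $d\ge c(d(y)+s)$ on it. So these sets are John domains with uniform constants.
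By \cite{ADM}, the divergence then has uniformly bounded right inverses, from $L_2$-functions with mean zero to $H^1_0$.
The integral of $f_d$ over $D_i$ is taken care of by the field $3\kappa|D_i|\phi_i$, and that over $G_i\setminus D_i$ is carried to infinity by a fixed field.
Hence $f_d$ is the divergence of a field which vanishes on $\Gamma$ and has Dirichlet norm at most $(C(\alpha_0)\lambda+o(1))\tau$.
Since the phases are Lipschitz half-spaces at infinity, we see in the same way that $\dv:\mathcal V\to L_2$ is surjective. In view of
$2|E(Z)|^2_{L_2}=|\nabla Z|_{L_2}^2+|\dv Z|^2_{L_2}$, problem \eqref{Zeq} has a unique solution, and
\begin{equation}\label{upper}
\cD:=\tau^{-2}\int2\mu|E(Z)|^2\le C(\alpha_0)\lambda^2+o(1).
\end{equation}
We define $p_i=\int Q\omega_i$.

Using rotated copies as before, we see that the quadratic mean of $\nabla Z$ over $B_{cd}(y)$ is $O(\tau/d)$. That of $Z$ is $O(\tau)$ for $d\ge1$ by Sobolev's inequality.
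It is $O(\tau\ell)$ everywhere, by Poincar\'e's inequality along a chain of $O(\ell)$ balls. Thus \eqref{schauder} gives
$$|\nabla Z|_{k,-1}+|\nabla Q|_{k-1,-2}\le C\tau\ell .$$
We integrate $\nabla Q$ along the paths described above, and along rays to infinity. This yields $|Q-p_i|\le C\tau\ell/d$ in $D_i$, and $|Q|\le C\tau\ell/d$ in $G_i\setminus D_i$.
Together with \eqref{ext}, this proves (a).

\subsection{The Pressures in the Cells}
Taking $\phi=Z$ and $\phi=\phi_1$ in \eqref{Zeq}, we obtain
\begin{equation}\label{balance}
\cD=3\lambda(m_1+m_2)\bar p+o(1),\qquad|p_1|\le C_\mu\cD^{1/2}\,\tau|\nabla\phi_1|_{L_2}+o(1).
\end{equation}
For a lower bound on $\cD$ consider $Y=\tau^{-1}Z(\tau\xi,\tau\zeta)$ on the box $|\xi_1|,|\xi_2|<2$, $|\zeta|<\pi$. There $|\nabla Y|_{L_2}^2\le C_\mu\cD+o(1)$,
the coordinates become Euclidean as $N\to\infty$, and the rescaled interface converges to $\cS_\alpha$ in $C^1$.
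The hole of fluid 2 is contained in $\{\xi_2=0,\ |\xi_1|<2\sin\alpha,\ |\zeta|<2\alpha\}$. Since $\dv Z=3\kappa$ in $D_2$, the flux of $Y$ through it has modulus $3\lambda m_2+o(1)$.
The normals of $\cS_\alpha$ in the box span $\R^3$, and $Y$ is tangent to the interface. Hence $|Y|_{H^1}\le C(\alpha_0)|\nabla Y|_{L_2}$, and
$\lambda^2\le C(\alpha_0)\cD+o(1)$. With \eqref{upper} and \eqref{balance} this gives (b).

Now let $\alpha=\alpha_0$ be small. Over $\{|\xi_1|<1,\ 1<|\zeta|<2\}$ the upper sheet of $\cS_\alpha$ is a graph of small slope. By its symmetries,
the integral of $\nu$ over this graph is $4$ times the unit vector in direction $\xi_2$. As $(Y|\nu)=o(1)$ there, the mean of $Y_2$ over the box is at most $C|\nabla Y|_{L_2}+o(1)$, with an absolute
constant. By the trace theorem the same bound holds for the $L_4$-norm of $Y_2$ on $\{\xi_2=0\}$. The hole has area at most $16\alpha^2$, so H\"older's inequality gives
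$$\lambda m_2\le C_\mu\alpha^{3/2}\cD^{1/2}+o(1).$$
We combine this with \eqref{channel}, \eqref{balance} and $m_1\le m_2$, to the result
$$|p_1|\le\frac{C_\mu\cD}{\lambda m_2|\log\alpha_0|}+o(1)\le\frac{C_\mu\bar p}{|\log\alpha_0|}+o(1).$$
Fix $\alpha_0$ such that $C_\mu/|\log\alpha_0|\le1/4$. Then $p_1\le\bar p/2$ for large $N$, and consequently $p_2\ge\bar p$.
Interchanging the fluids gives the second half of (c), and Proposition \ref{stress} is proved.

\subsection{Proof of Theorem \ref{profile}}
Choose $K$ such that $C_0/K<p_\alpha<K/C_0$ for all admissible $\alpha$. Given $\alpha$, $\lambda$ and $g$ with $|g|_{k,-1}\le\tau^{3/4}$, let $(w,a_1,a_2)$ be as in
Proposition \ref{rightinv}. By \eqref{curv} and Proposition \ref{stress}(a),
$$H(w)-g_\Gamma=g-\tilde g-F_1\psi_1-F_2\psi_2,\qquad F_i:=p_i-p_\alpha-a_i,$$
where $|\tilde g|_{k,-1}\le C\tau\ell\le\tau^{3/4}$. Let $\bar F=(m_1F_1+m_2F_2)/(m_1+m_2)$, and consider the map
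$$(g,\alpha,\lambda)\mapsto\big(\tilde g,\ \Pi(\alpha-F_1+F_2),\ \Pi(\lambda-\bar F)\big),$$
where $\Pi$ is the nearest point projection onto the respective parameter interval. Its domain is convex, and compact for locally uniform convergence.
The map is continuous in this topology. Indeed, so are the operators in Proposition \ref{rightinv} and their uniformly convergent Neumann series,
and $(U^\infty,P^\infty)$ and $(Z,Q)$ are unique in classes in which we have uniform bounds.
By the Schauder--Tychonoff theorem there is a fixed point. Since $a_i=o(1)$, parts (b) and (c) of Proposition \ref{stress} show that neither $\alpha$ nor $\lambda$ is an endpoint.
Hence $F_1=F_2=0$, and \eqref{ss2} holds.

Dilating by the factor $\kappa$ we obtain a solution with $\kappa=1$. The estimates in (b) and (c) follow from $\|w\|\le\delta$, from Proposition \ref{stress} and from the symmetry.
The graph is asymptotically conical, since $\partial_r(h/r)=r^{-2}V[h]=O(r^{-2}\log r)$. \qed

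\medskip
We increase $N_0$ such that $N_0^{-2/3}\le\delta_0$, with $\delta_0$ from Lemma \ref{weighted}.
From now on $N$ and the profile $(\Sigma,U,P)$ are fixed, constants may depend on them, and no symmetry is imposed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transformation to a Reference Flow}\label{s:trafo}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $\Gamma^\circ\subset\Omega$ be a smooth interface. We choose coordinates such that $0\in\Gamma^\circ$ and $\nu(0)=e_3$, and fix a small radius $r_0>0$.
In $B_{10r_0}$ the interface is the graph of a function $h^\circ$. Time will run through $[-T,0)$. Here $T$ is chosen last, and no constant depends on it.

\subsection{The Reference Flow}
Put $c(t)=U_3(r_0e_3/|t|)$, so that $|c(t)|\le C|\log|t||$. Let $\Sigma(t)$ be the surface which equals $|t|\Sigma$ in $B_{4r_0}$,
equals $\Gamma^\circ+e_3\int_{-T}^tc$ outside $B_{8r_0}$, and in between is the graph of
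$$\chi_{4r_0}(x')\,|t|h(x'/|t|)+(1-\chi_{4r_0}(x'))\Big(h^\circ(x')+\int_{-T}^tc\Big).$$
Further, let
$$u_*=\chi_{2r_0}\big(U(x/|t|)-c(t)e_3\big),\qquad\pi_*=\chi_{2r_0}|t|^{-1}P(x/|t|),\qquad z_*=(\nabla u_*,\pi_*).$$
In $B_{4r_0}$ the surfaces $\Sigma(t)$ are transported by $U(x/|t|)$, and outside $B_{r_0}$ by the vertical field which is evident from their definition.
Joining these fields by means of $\chi_{2r_0}$, we get a field $a$ on $\Sigma(t)$ which transports $\Sigma(t)$. The derivative along its trajectories is denoted by $D_t$.
In the sequel $d=(|x|^2+t^2)^{1/2}$. By Theorem \ref{profile},
\begin{equation}\label{refbounds}
|L_{\Sigma(t)}|+|z_*|+|\nabla a|\le C/d,\qquad|a|\le C\log(2d/|t|),
\end{equation}
with the corresponding bounds for derivatives. The field $a_*=u_*+ce_3-a$ vanishes in $B_{2r_0}$ and is bounded in $C^{10}$.
We call this situation the {\em compact case}. In the {\em conical case} the domain is $\R^3$, $\Sigma(t)=|t|\Sigma$ for all $t<0$, and the cut-off functions are omitted.

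Let $r_j=2^j|t|$, $A_0=B_{2r}$ with $r=|t|$, and $A_j=\{r_j/2<|x|<2r_j\}$ for $j\ge1$; for $j=0$ the symbol $r_j$ means $|t|$. In the compact case the annuli
whose radius exceeds the fixed number $r_0$ are merged into one set, to which we assign the smallest of their radii.
For functions in the bulk or on $\Sigma(t)$ we use the norms
$$|f|_{s,p;\beta}=\Big(\sum_jr_j^{-3\beta}\,|f(r_j\,\cdot)|^3_{W^s_p(A_j/r_j)}\Big)^{1/3},\qquad|f|_{s;\beta}=|f|_{s,3;\beta}.$$
The two-phase Stokes problem with interface $\Sigma(t)$ and data $(F,f_d,f,g)$ is
\begin{equation}\label{stokes}
\int(S(v,q)+F):\nabla\phi=\int(f|\phi)+\int_{\Sigma(t)}(g|\phi)\quad\text{for test fields }\phi,\qquad\dv v=f_d .
\end{equation}
In the compact case it is posed in a small translate of $\Omega$, with $v=0$ on the boundary and $\int q=0$. We always write $z=(\nabla v,q)$.
By Corollary \ref{stokescor} we have in both cases, for $1\le\beta\le3/2$ and uniformly in $t$,
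\begin{align}
|z|_{0,4;\beta-2}&\le C\big(|(F,f_d)|_{0,4;\beta-2}+|f|_{0,2;\beta-3}+|g|_{0;\beta-2}\big),\label{S1}\\
|z|_{1;\beta-2}&\le C\big(|(F,f_d)|_{1;\beta-2}+|f|_{0;\beta-3}+|g|_{2/3;\beta-2}\big).\label{S2}
\end{align}
In the compact case the norms of $f$ on the right are dominated by $|f|_{L_2}$ and $|f|_{L_3}$, respectively.
Fix a ball $B^\circ\subset B_1$ with positive distance from $\Sigma$. Let $\langle v\rangle$ be the mean of $v$ over $|t|B^\circ$, and $\tilde v=v-\langle v\rangle$.
Summing Poincar\'e inequalities over the annuli gives
\begin{equation}\label{hardy}
|\tilde v|_{1,4;\beta-1}\le C_\beta|\nabla v|_{0,4;\beta-2},\qquad\beta>1 .
\end{equation}

\subsection{The Transformed Problem}
Let $(u,\pi,\Gamma)$ be a solution of \eqref{NS} starting at time $-T$, and let $b=\partial_tu+(u|\nabla)u$ be its acceleration. We define a moving centre by
$$\dot x_c=\langle u(t,x_c+\cdot)\rangle-\langle U(\cdot/|t|)\rangle,\qquad x_c(-T)=0 .$$
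Suppose that $x_c$ is small, and that $\Gamma(t)-x_c(t)$ is the normal graph of a small function $w(t)$ over $\Sigma(t)$.
Let $\theta_w$ be the extension of $w\nu$ which is constant along the normals, multiplied by $\chi(\dist(x,\Sigma(t))/(c_1d))$. The constant $c_1$ is so small
that $\theta_w$ is well defined and vanishes on $|t|B^\circ$ and near the wall. With the Hanzawa transform $\Theta(x)=x_c+x+\theta_w(x)$ we set
$$v=u\circ\Theta-u_*,\qquad q=\pi\circ\Theta-\pi_*\qquad\text{in }\Omega-x_c,$$
and normalize $\pi$ by $\int q=0$. Note that $\dot x_c=\langle v\rangle-ce_3$.

The pair $(u_*,\pi_*)$ solves \eqref{stokes} with the surface force $H\nu$, up to errors which vanish in $B_{2r_0}$ and are bounded in $C^1$.
We pull back the weak form of the momentum balance and subtract this equation. Up to the same errors, $(v,q)$ then solves \eqref{stokes} with
\begin{equation}\label{nldata}
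(F,f_d)=\cA(\nabla\theta_w)(z_*+z),\qquad f=-\det\nabla\Theta\;(\rho b)\circ\Theta,\qquad g=\cH(w).
\end{equation}
Here $\cA$ is analytic with $\cA(0)=0$, and $\cH(w)$ is the increment of the curvature vector, weighted with the area element. It is a
quasilinear expression of second order with $\cH(0)=0$. The linear parts at $w=0$, $z=0$ are denoted by $\cA_1w$ and $\cH_1w$. Thus $\cA_1$ is of first order, and
$\cH_1w=(\Delta_{\Sigma(t)}w)\nu$ up to terms of order at most one.
The normal of the graph is parallel to $\nu-(I-wL)^{-1}\nabla w$, so the kinematic condition becomes
\begin{equation}\label{kin}
D_tw+(a_w|\nabla w)=(\tilde v+a_*|\nu),\qquad a_w=(I-wL)^{-1}\cP(\tilde v+a_*-wD_t\nu).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Linearized Problem}\label{s:lin}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
On an interval $J=[t_0,t_1]$ with $t_1<0$, and for data $\sff=(F,f_d,f,g,g_w)$, we study the problem
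\begin{equation}\label{lin}
\begin{aligned}
&(v,q)\text{ solves \eqref{stokes} with data }\big((F,f_d)+\cA_1w,\ f,\ g+\cH_1w\big),\\
&D_tw+(a'|\nabla w)-(\tilde v|\nu)=g_w\quad\text{on }\Sigma(t).
\end{aligned}
\end{equation}
Let $0<\gamma\le1/6$ and $\beta=4/3+\gamma$. In the conical case $a'=0$, and in the compact case $a'$ is a tangent field with
\begin{equation}\label{drift}
|\nabla^ja'|\le|t|^{-\gamma/2}d^{\gamma-j},\qquad0\le j\le4 .
\end{equation}
The solution is measured in the norm
$$|w|_{\EE_\gamma(J)}=\sup_J|w|_{7/3;1+\gamma}+\Big(\int_J|w|^3_{8/3;\beta}\,dt\Big)^{1/3},$$
and $|\sff|_{\FF_\gamma(J)}$ is the $L_3(J)$-norm of the sum of $|g_w|_{5/3;\beta-1}$ and the three norms on the right of \eqref{S2}.
By \eqref{S2}, these two quantities control the $L_3(J)$-norm of $|z|_{1;\beta-2}$. Solutions are understood to have finite norms.
Our first result says that $w$ is controlled by its values near the handles.

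\begin{proposition}\label{apriori}
There are constants $C,R$, independent of $J$ and $a'$, such that in both cases the solutions of \eqref{lin} satisfy
\begin{equation}\label{LY}
|w|_{\EE_\gamma(J)}\le C\big(|w(t_0)|_{7/3;1+\gamma}+|\sff|_{\FF_\gamma(J)}+[w]_{R,J}\big),
\end{equation}
where
$$[w]_{R,J}^3=\int_J\int_{\Sigma(t)\cap B_{R|t|}}d^{-3\beta-2}|w|^3\,dt .$$
In the conical case \eqref{lin} has a unique solution $(\tilde v,q,w)$ for all data and initial values of finite norm.
\end{proposition}

\begin{proof}
{\bf Step 1.} Consider the principal part of \eqref{lin} for a flat interface at rest. We subtract the solution of the Stokes problem with $w=0$.
By \eqref{flatflow}, what remains is an equation $\partial_tw+\bar\mu^{-1}\Lambda w=\tilde g$. This has maximal $L_3$-regularity in $W_3^{5/3}(\R^2)$,
with domain $W_3^{8/3}$ and trace space $W_3^{7/3}$.

Now we localize, as in \cite[Section 3]{KPW}, but at the scale $d$. For small $\eta>0$, cover the moving surface by cylinders with bounded overlap. They follow the flow of $a+a'$ and have
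radius and duration $\eta r$, where $r$ is the value of $d$ at the centre. By \eqref{refbounds} and \eqref{drift}, $d$ is comparable to $r$ on such a cylinder. After dilation to unit size, the flow
differs from a translation by $O(\eta^{1/2})$ in $C^4$. We use coordinates which are transported by this flow, and extend them along the normal.
Then the drift disappears, and no new terms arise in the bulk, where there is no time derivative. So the problem is a small perturbation of the flat one.
Multiplying $(\tilde v,q,w)$ by cut-off functions produces commutators of lower order. Summing the third powers of the local estimates with the weights $r^{-3-3\gamma}$, we obtain
$$|w|_{\EE_\gamma(J)}^3\le C\Big(|w(t_0)|^3_{7/3;1+\gamma}+|\sff|^3_{\FF_\gamma(J)}+\int_J\big(|w|_{2;\beta}+|z|_{0;\beta-2}+|\tilde v|_{0;\beta-1}\big)^3dt\Big).$$
By \eqref{S1} and \eqref{hardy}, the terms with $z$ and $\tilde v$ are bounded by $|w|_{2;\beta}$ and the data. Interpolation then gives \eqref{LY} with $R=\infty$.

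\smallskip\noindent{\bf Step 2.} Let $R$ be large, and consider a trajectory $x(t)$ of $a+a'$ with $|x(t')|\ge R|t'|$ for some $t'\in J$. Put $r=|x(t_1)|$ and $I=[-4r/R,0]\cap J$.
By \eqref{refbounds} and \eqref{drift} we have $|x(t)|=(1+o(1))r$ on $I$ as $R\to\infty$, and the area element changes by a factor $1+o(1)$. In particular $t'\in I$.
Either $t_0\in I$, or $I$ contains the interval $I'=[-4r/R,-2r/R]$, on which $|x(t)|\le R|t|$. In the second case
$$\int_I|w|^3dt\le C\int_{I'}|w|^3dt+C(r/R)^3\int_I|(\tilde v|\nu)+g_w|^3dt,$$
and in the first case this holds with $(r/R)|w(t_0)|^3$ in place of the integral over $I'$. Multiply by $r^{-3\beta-2}$ and integrate over the trajectories. This gives
$$[w]_{\infty,J}\le C\big([w]_{R,J}+|w(t_0)|_{7/3;1+\gamma}\big)+CR^{-1}\big(|w|_{\EE_\gamma(J)}+|\sff|_{\FF_\gamma(J)}\big),$$
and \eqref{LY} follows.

\smallskip\noindent{\bf Step 3.} In the conical case Corollary \ref{stokescor} eliminates $(\tilde v,q)$, and we may subtract an extension of the initial value.
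If $|J|/|t_1|$ is small, the last term in \eqref{LY} can be absorbed, which gives uniqueness. For existence we split the datum by a partition of unity, solve the flat problems of Step 1, cut off and add.
By the estimates of Step 1, the relative error of this approximate solution is $O(\eta^{1/2})$ plus terms of lower order, and the latter are small when $|J|/|t_1|$ is small.
A Neumann series gives the solution, and finitely many such steps cover an arbitrary $J$.
\end{proof}

Consider the conical case with $\gamma=1/6$ and $\sff=0$. Let $X$ be the space of functions on $\Sigma=\Sigma(-1)$ with norm $|\cdot|_{7/3;7/6}$, and let $W(t)=|t|^{-1}w(t,|t|\,\cdot)$. Then
$$|W(t)|_X=|t|^{1/6}|w(t)|_{7/3;7/6}.$$
By scale invariance, $\cT(s):W(-1)\mapsto W(-e^{-s})$ is a $C_0$-semigroup on $X$. For fixed $s$ the last term in \eqref{LY} is a compact seminorm of $W(-1)$, by the Aubin--Lions lemma.
So the measure of noncompactness of $\cT(s)$ is at most $Ce^{-s/6}$, and the essential growth bound of $\cT$ is at most $-1/6$.
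Therefore, in each half-plane $\{{\rm Re}\ge\omega\}$ with $\omega>-1/6$, the spectrum of the generator consists of finitely many eigenvalues of finite algebraic multiplicity,
and the semigroup splits accordingly \cite[Section V.3]{EN}.

{\em We now fix $\gamma\in(0,1/12)$} such that no eigenvalue has real part $-\gamma$. There are a projection $\sP$ of finite rank, commuting with $\cT$, and $\epsilon>0$ such that
\begin{equation}\label{dich}
|\cT(s)(I-\sP)|\le Ce^{-(\gamma+\epsilon)s},\qquad|\cT(-s)\sP|\le Ce^{(\gamma-\epsilon)s},\qquad s\ge0 .
\end{equation}
In the compact case we set $W(t)=|t|^{-1}(\chi_{r_0}w)(t,|t|\,\cdot)\in X$.

\begin{proposition}\label{bvp}
There is a space $Y\subset C_c^{10}(\Sigma)$, which $\sP$ maps isomorphically onto its range, such that the following holds for small $T$.
If $w$ solves \eqref{lin} in the compact case on $J=[-T,t_1]$, and
$$w(-T)=TW_0(\cdot/T)\ \text{ with }W_0\in Y,\qquad\sP W(t_1)=0,$$
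then $|w|_{\EE_\gamma(J)}\le C|\sff|_{\FF_\gamma(J)}$, with $C$ independent of $T$ and $t_1$.
\end{proposition}

\begin{proof}
Let $n_0=|w|_{\EE_\gamma(J)}+|\sff|_{\FF_\gamma(J)}$, $T_n=2^{-n}T$ and $J_n=[-T_n,-T_{n+1}]\cap J$.
The triple $\chi_{r_0}(\tilde v,q,w)$ solves the conical problem. Its data consist of three parts, which we estimate in $\FF_{1/6}(J_n)$.
The part $\chi_{r_0}\sff$ has norm at most $CT_n^{\gamma-1/6}|\sff|_{\FF_\gamma(J_n)}$.
By \eqref{drift} and $2\gamma<1/6$, the drift term $\chi_{r_0}(a'|\nabla w)$ has norm at most $CT_n^{3\gamma/2-1/6}n_0$.
The commutators are supported where $d$ is comparable to $r_0$, and have norm at most $Cn_0$. Here the logarithm in $(a|\nabla\chi_{r_0})w$ is harmless, since $w$ is bounded in $W_3^{7/3}$.
Hence, for $t\in J_n$,
$$W(t)=\cT(\log(T_n/|t|))W(-T_n)+E_n(t),$$
where $T_n^{-\gamma}|E_n(t)|_X\le C|\sff|_{\FF_\gamma(J_n)}+CT_n^{\gamma/2}n_0$.
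We solve this recursion forward for $(I-\sP)W$, and backward from $t_1$ for $\sP W$. By \eqref{dich} and Young's inequality,
the numbers $\omega_n=T_n^{-\gamma}\sup_{J_n}|W|_X$ satisfy
$$|(\omega_n)|_{\ell_3}\le C_1T^{-\gamma}|(I-\sP)W_0|_X+C|\sff|_{\FF_\gamma(J)}+CT^{\gamma/2}n_0,$$
with $C_1$ depending only on $\cT$. Since $C_c^{10}(\Sigma)$ is dense in $X$, we can choose $Y$ so close to the range of $\sP$ that $C_1|(I-\sP)W_0|_X\le|W_0|_X/2$ on $Y$.
Then the first term on the right is absorbed. As $Y$ has finite dimension, $|w(-T)|_{7/3;1+\gamma}\le C\omega_0$. Moreover $[w]_{R,J}\le C|(\omega_n)|_{\ell_3}$ if $RT\le r_0$.
The claim follows from \eqref{LY}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Blow-Up Result}\label{s:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
A state $(u^\circ,\Gamma^\circ)\in\cPM$ is called smooth if $\Gamma^\circ$ is smooth and $u^\circ$ is smooth up to the boundary of each phase.
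By the smoothing property of the semiflow, such states are dense in $\cPM$.

\begin{theorem}\label{main}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary, and let $\rho_1,\rho_2,\mu_1,\mu_2,\sigma>0$. Let $N\ge N_0(\mu_1,\mu_2)$, and let $\Sigma$ be the surface of Theorem \ref{profile}.
Suppose that $(u^\circ,\Gamma^\circ)\in\cPM$ is smooth, $x^\circ\in\Gamma^\circ$ and $\varepsilon>0$.

Then there is $(u_0,\Gamma_0)\in\cPM$, where $\Gamma_0$ coincides with $\Gamma^\circ$ outside $B_\varepsilon(x^\circ)$ and has $N-1$ additional handles, and where
$$|u_0-u^\circ|_{H^1(\Omega)}+\big||\Gamma_0|-|\Gamma^\circ|\big|\le\varepsilon,$$
such that the solution of \eqref{NS} has a maximal time of existence $t_*<\varepsilon$. As $t\to t_*$ the following holds.\\
(a) There are $\gamma>0$ and points $x_c(t)\to x_*\in\Omega$ such that
$$\frac{\Gamma(t)-x_c(t)}{\sigma(t_*-t)}\to\Sigma$$
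as normal graphs, locally in $W^2_6$, at the rate $(t_*-t)^\gamma$. In particular,
$$\max|L_{\Gamma(t)}|\ge c/(t_*-t)\quad\text{with some }c>0 .$$
(b) $\Gamma(t)$ converges in the Hausdorff distance to a Lipschitz surface which is homeomorphic to $\Gamma^\circ$. The convergence is in $C^1$ away from $x_*$.\\
(c) $|u(t)|_{L_\infty}\le C|\log(t_*-t)|$.
\end{theorem}

Starting the solution at a slightly later time, we obtain blow-up from smooth data with real analytic interface.
For the proof we return to the setting of Section \ref{s:trafo}, with $x^\circ=0$ and $\sigma=1$. The singular time is $t=0$.

\subsection{The Initial Data}
Choose a piecewise smooth $\pi^\circ$ whose jump is prescribed by the normal stress condition on $\Gamma^\circ$, and let $f^\circ=-\dv S(u^\circ,\pi^\circ)\in L_\infty(\Omega)$.
For $W_0\in Y$ with $T^{-\gamma}|W_0|_X$ small, let $\Gamma_0$ be the normal graph of $TW_0(\cdot/T)$ over $\Sigma(-T)$.
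Let $(u_0,\pi_0)$ solve the two-phase Stokes problem in $\Omega$ with interface $\Gamma_0$, surface force $H\nu$ and body force $f^\circ$.
Then $(u_0,\Gamma_0)$ belongs to $\cPM$ and depends continuously on $W_0$. The field $f^\circ$ only serves to define $u_0$; it does not act during the evolution.

The interfaces $\Gamma_0$ and $\Gamma^\circ$ differ only in $B_{8r_0}$. There both have area $O(r_0^2)$ and curvature $O(1/d)$, with constants independent of $r_0$ and $T$.
By the trace theorem on dyadic annuli, their surface forces differ by $O(r_0^{1/2})$ in $H^{-1}$. The viscosities differ only in $B_{8r_0}$, so the energy estimate gives $|u_0-u^\circ|_{H^1}\le Cr_0^{1/2}$.
We fix $r_0$ such that the approximation claims of the theorem hold.

Let $\eta_0>0$ be a small number, independent of $T$. We denote by $\cO$ the set of all $(t_1,W_0)\in[-T,0)\times Y$ for which the solution with these data at time $-T$
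exists on $J=[-T,t_1]$, is a graph as in Section \ref{s:trafo}, and satisfies
$$\cN:=|w|_{\EE_\gamma(J)}+\sup_J|x_c|<\eta_0 .$$
Since the semiflow is continuous, with $\Gamma(t)\in W_6^{8/3}$, the set $\cO$ is relatively open, and $\cN$ and $\sP W(t_1)$ are continuous on it.

Let $(t_1,W_0)\in\cO$. On a surface, $W_3^{7/3}$ embeds into $W^2_6$, and $W_3^{4/3}$ is an algebra of multipliers on $W_3^{2/3}$.
In the bulk, $W^1_6$ is an algebra of multipliers on $W^1_3$. With $\beta=4/3+\gamma$ this yields
\begin{equation}\label{quadr}
\begin{aligned}
|\cA(\nabla\theta_w)(z_*+z)-\cA_1w|_{1;\beta-2}&\le C\cN\big(|w|_{8/3;\beta}+|z|_{1;\beta-2}\big),\\
|\cH(w)-\cH_1w|_{2/3;\beta-2}&\le C\cN|w|_{8/3;\beta},
\end{aligned}
\end{equation}
as well as $|\nabla\theta_w|\le C\cN$ and $|\cA(\nabla\theta_w)z_*|_{0,4;\gamma-1}+|\cH(w)|_{0;\gamma-1}\le C\cN$.
We insert \eqref{nldata} into \eqref{S1}, with weight $1+\gamma$, and into \eqref{S2}. For small $\eta_0$ we obtain at each time
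\begin{equation}\label{zbounds}
|z|_{0,4;\gamma-1}\le C(1+|b|_{L_2}),\qquad|z|_{1;\beta-2}\le C(1+|w|_{8/3;\beta}+|b|_{L_3}).
\end{equation}
At $t=-T$ the first estimate holds with $f^\circ$ in place of $b$. In particular $|\nabla u_0|_{L_{12/5}}\le C$.

\subsection{The Acceleration}
The viscous forces are of order $|t|^{-1/2}$ in $L_2$. The next lemma shows that the inertial force is much smaller.

\begin{lemma}\label{acc}
If $T$ is small and $(t_1,W_0)\in\cO$, then
$$|b(t)|_{L_2}^2+\int_{-T}^t|\nabla b|_{L_2}^2\,ds\le C|\log|t||,\qquad-T<t\le t_1 .$$
\end{lemma}

\begin{proof}
A dot denotes the material derivative. For $t>-T$ we have $b\in H^1_0(\Omega)$ and $\dv b=\psi:={\rm tr}(\nabla u)^2$. Let $B=\cB\psi$, where $\cB$ is Bogovskii's right inverse of the divergence on $\Omega$.
It is bounded from $L_p$ to $W^1_{p,0}$ for $1<p<\infty$, and from $(H^1)^*$ to $L_2$; see \cite{GHH}. We estimate
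$$\Phi=\int_\Omega\rho\,(|b-B|^2+|B|^2).$$

\smallskip\noindent{\bf Step 1.} We claim that $\liminf_{t\downarrow-T}\Phi(t)\le C$. The field $B$ is continuous in $H^1$ up to $t=-T$, and $|B(-T)|_{L_2}\le C|\nabla u_0|^2_{L_{12/5}}\le C$.
Let $X_s$ be the flow of $u$ from time $-T$ to $-T+s$, and write $\phi_s=\phi\circ X_s^{-1}$. For piecewise $C^1$ fields $\phi\in H^1_0$ put
$$\cI(s,\phi)=\int_\Omega\big(\mu|E(\phi_s)|^2-(\pi_0)_s\dv\phi_s-(f^\circ_s|\phi_s)\big)+\int_{\Gamma(-T+s)}\dv_\Gamma\phi_s .$$
By its definition, $u_0$ minimizes $\cI(0,\cdot)$. The derivative $\partial_s\cI$ is continuous, and $\bar u(s)=u\circ X_s$ tends to $u_0$ in $C^1$ on each phase. Therefore
$$\int_0^s\partial_\phi\cI(s',\bar u)\,\partial_{s'}\bar u\,ds'=\cI(0,\bar u(s))-\cI(0,u_0)+o(s)\ge o(s).$$
Also $\partial_\phi\cI(s,\bar u(s))\to0$ in $H^{-1}$, so we may replace $\partial_s\bar u=b\circ X_s$ by $(b-B)\circ X_s$ in this inequality. As $b-B$ is solenoidal, the momentum balance turns it into
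$$\int_0^s\int_\Omega(\rho b+f^\circ_{s'}|b-B)\,ds'\le o(s).$$
This proves the claim.

\smallskip\noindent{\bf Step 2.} We now work on an interval where $\Phi\le|t|^{-\gamma}$. By \eqref{refbounds} and \eqref{zbounds},
\begin{equation}\label{L4}
\begin{aligned}
|\nabla u|_{L_4}+|\pi|_{L_4}&\le C|t|^{-1/4}+C|t|^{\gamma-1/4}|z|_{0,4;\gamma-1}\le C|t|^{-1/4},\\
|\nabla^2u|_{L_2}^2&\le C|t|^{-1}+C|t|^{-1/3}|z|^2_{1;\beta-2}\\
&\le C_\epsilon\big(|t|^{-1}+|w|_{8/3;\beta}^3\big)+\epsilon|\nabla b|_{L_2}^2
\end{aligned}
\end{equation}
for each $\epsilon>0$. Here we used $|\nabla^2\theta_w|_{L_4}\le C|t|^{-1/4}$ and $|b|_{L_3}^2\le C|b|_{L_2}|\nabla b|_{L_2}$.
Differentiate the identity
$$\int_\Omega\big(\rho(b|\phi)+S(u,\pi):\nabla\phi\big)+\int_\Gamma\dv_\Gamma\phi=0$$
in time, for a test field with $\dot\phi=0$. The result is
\begin{equation}\label{diffeq}
\int_\Omega\big(\rho(\dot b|\phi)+S(b,\dot\pi):\nabla\phi\big)=\int_\Omega R_\Omega:\nabla\phi+\int_\Gamma R_\Gamma:\nabla_\Gamma\phi .
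\end{equation}
Here $|R_\Omega|\le C(|\nabla u|+|\pi|)|\nabla u|$, and $R_\Gamma$ is linear in $\nabla u|_{\Omega_1}$ and polynomial in $\nu$.
The surface integral is a sum of terms
$$\int_\Gamma r\,(\nu_j\partial_k\phi_i-\nu_k\partial_j\phi_i)=\int_{\Omega_1}(\partial_jr\,\partial_k\phi_i-\partial_kr\,\partial_j\phi_i),$$
with $r$ of the same form as $R_\Gamma$. Since $|w|_{2,6;1+\gamma}\le C$, the normal has a bounded extension whose gradient is $O(|t|^{-1/4})$ in $L_4$.
So the right-hand side of \eqref{diffeq} is at most $C(|t|^{-1/2}+|\nabla^2u|_{L_2})|\nabla\phi|_{L_2}$.

Next, $\dot B=\cB\dot\psi-\cB\dv(\psi u)+(u|\nabla)B$, and $|\dot\psi|\le C(|\nabla u||\nabla b|+|\nabla u|^3)$. We estimate $\dot\psi$ in $L_{6/5}$ and use $|u|_{L_\infty}\le C|\nabla u|_{L_4}$. This gives
$$|\dot B|_{L_2}\le C\big(|t|^{-1/4}|\nabla b|_{L_2}+|t|^{-3/4}\big),\qquad|\nabla B|_{L_2}\le C|t|^{-1/2}.$$
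Now take $\phi=b-B$ in \eqref{diffeq}, so that $\dot\pi$ drops out. By Korn's inequality and \eqref{L4} there is $c>0$ with
$$\frac{d\Phi}{dt}+c|\nabla b|_{L_2}^2\le C\big(|t|^{-1}+|w|_{8/3;\beta}^3\big).$$
We integrate, starting from the times provided by Step 1, and get $\Phi+c\int|\nabla b|^2_{L_2}\le C|\log|t||$.
For small $T$ this is less than $|t|^{-\gamma}/2$. By continuity, the assumption $\Phi\le|t|^{-\gamma}$ then holds on all of $(-T,t_1]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
{\bf Step 1.} We claim that for small $\eta_0$ and $T$,
\begin{equation}\label{improve}
(t_1,W_0)\in\cO,\quad\sP W(t_1)=0\qquad\Longrightarrow\qquad\cN\le\eta_0/2 .
\end{equation}
Below, $o(1)$ refers to $T\to0$ and is uniform on $\cO$. We have $|b|_{L_3}^3\le C|b|_{L_2}^{3/2}|\nabla b|_{L_2}^{3/2}$. So Lemma \ref{acc} and H\"older's inequality on dyadic intervals give
$$\int_J|b|_{L_3}^3\,dt\le C\sum_nT_n^{1/4}|\log T_n|^{3/2}=o(1).$$
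By \eqref{zbounds} and \eqref{hardy}, the $L_3(J)$-norms of $|z|_{1;\beta-2}$ and $|a_w|_{5/3;\beta-1}$ are at most $C\cN+o(1)$. Furthermore,
$\tilde v$ and $a_w$ are $O(|\log|t||^{1/2}d^\gamma)$ in $C^{1/4}$ at the scale $d$. Since $v$ vanishes on the wall, it follows that
\begin{equation}\label{sup}
|u(t)|_{L_\infty}+|\dot x_c(t)|\le C|\log|t||,
\end{equation}
and so $x_c=o(1)$.

The drift $a_w$ is not small. Let $a'$ be its mollification at the scale $|t|^{\gamma/10}d$. Then $a'$ satisfies \eqref{drift} for small $T$, while $a''=a_w-a'$ is $o(1)$ uniformly. Consequently
\begin{align*}
|(a''|\nabla w)|_{5/3;\beta-1}&\le C\big(|a_w|_{5/3;\beta-1}|\nabla w|_{L_\infty}+|a''|_{L_\infty}|w|_{8/3;\beta}\big)\\
&\le C\cN|a_w|_{5/3;\beta-1}+o(1)|w|_{8/3;\beta}.
\end{align*}
The errors of the reference flow and the term $(a_*|\nu)$ have norm $O(T^{1/3})$ in $\FF_\gamma(J)$. Together with \eqref{quadr}, this shows that
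\eqref{nldata}, \eqref{kin} is a problem of the form \eqref{lin} with $|\sff|_{\FF_\gamma(J)}\le C\cN^2+o(1)$.
Proposition \ref{bvp} gives $\cN\le C\cN^2+o(1)$, and \eqref{improve} follows.

\smallskip\noindent{\bf Step 2.} Fix $t_2\in(-T,0)$. The set of zeros of $\sP W(t_1)$ in $\cO\cap\{t_1\le t_2\}$ is compact. Indeed, it is bounded, so let $(t_1,W_0)$ be a limit of such zeros.
By \eqref{improve} and continuous dependence, the solution belonging to $W_0$ satisfies $\cN\le\eta_0/2$ on each interval $[-T,t]$ with $t<t_1$ on which it exists.
Lemma \ref{acc} and \eqref{L4} verify the hypotheses of Lemma \ref{cont}. So the solution exists beyond $t_1$, and $(t_1,W_0)\in\cO$.

By homotopy invariance, the Brouwer degree of $W_0\mapsto\sP W(t_1)$ on the slice of $\cO$ at $t_1$ does not depend on $t_1\in[-T,t_2]$.
For $t_1=-T$ this map is the isomorphism $\sP|_Y$ on a neighbourhood of zero. Hence for every $t_2<0$ there is $W_0$ with $(t_2,W_0)\in\cO$ and $\cN\le\eta_0/2$.
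Let $t_2\to0$ and take an accumulation point of these $W_0$. By the argument just given, its solution exists on $[-T,0)$, and
$$\sup_{-T\le t<0}|w(t)|_{7/3;1+\gamma}\le\eta_0/2 .$$

\smallskip\noindent{\bf Step 3.} The last bound says that $|t|^{-1}w(t,|t|\,\cdot)=O(|t|^\gamma)$ locally in $W_3^{7/3}(\Sigma)$, hence locally in $W_6^2(\Sigma)$.
Since $\Sigma$ is not flat, the curvature of $\Gamma(t)$ is at least $c/|t|$ somewhere, and the solution cannot be continued to $t=0$. With \eqref{sup} this proves (a) and (c).
As the velocity is integrable in time, $\Gamma(t)$ converges in the Hausdorff distance. Away from $x_*$ it is bounded in $W^2_6$, hence converges in $C^1$.
Finally, $|w|/d+|\nabla w|\le C\eta_0d^\gamma$. So in the region $|t|\le|x-x_c|\le9r_0$ the interface is a graph of small slope over the horizontal plane.
The limit is therefore a Lipschitz graph near $x_*$, and it is homeomorphic to $\Gamma^\circ$. This proves (b). \qed

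%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix: Transmission Problems and Continuation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Stokes Problems in Weighted Spaces}
We use problem \eqref{stokes} in two versions. In the {\em free} problem there is no constraint on the interface.
In the {\em constrained} problem $v$ and the test fields are tangent to it. Both are elliptic transmission problems, the complementing condition being a consequence of the energy identity.
We recall the local estimates; cf.\ \cite{ADN}, \cite[Chapter 8]{PS16}, and \cite{DK18} for weak solutions in $L_p$. Norms on the left are taken on a compact subset of the open set used on the right.
For the constrained problem with $f=0$ and an interface of class $C^{k+2,1/2}$,
\begin{equation}\label{schauder}
|v|_{C^{k+1,1/2}}+|\nabla q|_{C^{k-1,1/2}}\le C\big(|v|_{H^1}+|(F,f_d,g)|_{C^{k,1/2}}\big).
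\end{equation}
For the free problem with an interface of class $C^3$,
\begin{equation}\label{localLp}
\begin{aligned}
|z|_{L_4}&\le C\big(|z|_{L_2}+|(F,f_d)|_{L_4}+|f|_{L_2}+|g|_{L_3}\big),\\
|z|_{W^1_3}&\le C\big(|z|_{L_2}+|(F,f_d)|_{W^1_3}+|f|_{L_3}+|g|_{W_3^{2/3}}\big).
\end{aligned}
\end{equation}
Let $[f]_j$ be the quadratic mean of $f$ over $A_j$ at $t=-1$, or over the part of the interface in $A_j$.

\begin{lemma}\label{weighted}
There is $\delta_0=\delta_0(\mu_1,\mu_2)>0$ with the following property. Consider in $\R^3$ either the constrained problem for the plane $y_3=0$, or the free problem for a $C^1$-interface
which outside a ball is a graph of slope at most $\delta_0$. Let $-2<\beta<-1/4$ and $1\le p\le\infty$. If the sequence
$$2^{-j\beta}\big([(F,f_d)]_j+2^j[f]_j+[g]_j\big)$$
belongs to $\ell_p$, then there is a solution with $(2^{-j\beta}[z]_j)\in\ell_p$. It satisfies the corresponding estimate, and $z$ is unique.
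\end{lemma}

\begin{proof}
Since $-2<\beta<0$, the gradients of the Newtonian potentials of $f$ and $g$ satisfy the condition imposed on $F$. So we may assume $f=g=0$.
We claim that a solution of the homogeneous problem in $B_R$ satisfies
\begin{equation}\label{decay}
|z|_{L_2(B_r)}\le C(r/R)^{5/4}|z|_{L_2(B_R)},\qquad1\le r\le R .
\end{equation}
For a flat interface $z$ is locally bounded, and this holds with exponent $3/2$ and a constant $C_2$. In the other case choose $\vartheta<1/2$ with $2C_2\vartheta^{1/4}\le1$.
It suffices to prove $|z|_{L_2(B_\vartheta)}\le\vartheta^{5/4}|z|_{L_2(B_1)}$ whenever the viscosity differs from the flat one on a subset of $B_1$ of small measure, and to iterate this at all large scales.
Suppose that $z_n$, with $|z_n|_{L_2(B_1)}=1$, are counterexamples for which this measure tends to zero. A subsequence converges weakly to a flat solution.
We test the difference of the equations with the difference of the velocities, times a cut-off function. This shows that the gradients, and then the pressures, converge strongly in $L_2(B_{1/2})$, which contradicts the flat estimate.

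The solution operator $(F,f_d)\mapsto z$ is bounded and symmetric on $L_2(\R^3)$. By \eqref{decay} and duality, its norm from $L_2(A_i)$ to $L_2(A_j)$ is at most $C2^{-5|i-j|/4}$. Hence
$$[z]_j\le C\sum_{i\ge j}2^{(i-j)/4}[(F,f_d)]_i+C\sum_{i<j}2^{-11(j-i)/4}[(F,f_d)]_i,$$
which gives existence and the estimate. Uniqueness follows from \eqref{decay} as $R\to\infty$.
\end{proof}

\begin{corollary}\label{stokescor}
Estimates \eqref{S1} and \eqref{S2} are valid. In the conical case \eqref{stokes} is solvable in these norms, uniquely up to constants in $v$.
\end{corollary}

\begin{proof}
In the conical case we scale to $t=-1$, and combine Lemma \ref{weighted} with \eqref{localLp} on the annuli. In the compact case the norms of the data dominate those of
$(F,f_d)$ in $L_2$ and of $f,g$ in $H^{-1}$, uniformly in $t$. So the energy estimate bounds $z$ in $L_2$, and local regularity gives the required bounds outside $B_{r_0/2}$.
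Then we apply the conical estimate to $\chi_{r_0}(v,q)$.
\end{proof}

\subsection{A Continuation Criterion}
The norms controlled in Section \ref{s:main} are weaker than those of the phase manifold. The following lemma closes this gap.

\begin{lemma}\label{cont}
Let $(u,\pi,\Gamma)$ solve \eqref{NS} on a bounded interval $[t_0,t_1)$. Suppose that $|u|_{W^1_4}+|\pi|_{L_4}+|\partial_tu|_{L_2}$ is bounded, that $\Gamma(t)$ is bounded in $W^2_6$,
and that it converges in $C^1$ to an embedded surface $\Gamma(t_1)\subset\Omega$. Then the solution extends beyond $t_1$.
\end{lemma}

\begin{proof}
The velocity converges uniformly as $t\to t_1$. Let $x_0\in\Gamma(t_1)$ and $\eta>0$. After a rotation and a Galilean transformation, there is a cylinder $[t_2,t_1)\times B_{2R_0}(x_0)$
in which the interface is the graph of a function $h$, and $|\nabla h|+|u|\le\eta$. The function $h$ is bounded in $C^{5/3}$, and $\partial_th=u_3-(u'|\nabla h)$ is bounded in $C^{1/4}$.
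By interpolation, $\nabla h$ is H\"older continuous in time with exponent $8/17>5/12$.

Flatten the interface by $x_3\mapsto x_3-h$. For $t<t_1$ let $n(r)$ be the norm of $(u,\pi,\jump\pi,h)$ on $[t_2,t]\times B_r(x_0)$ in the class of maximal $L_6$-regularity, that is, in
\begin{gather*}
H^1_6(L_6)\cap L_6(H^2_6),\qquad L_6(H^1_6),\qquad Y^1:=W_6^{5/12}(L_6)\cap L_6(W_6^{5/6}),\\
W_6^{23/12}(L_6)\cap H^1_6(W_6^{11/6})\cap L_6(W_6^{17/6}).
\end{gather*}
By \cite[Proposition 3.3]{KPW}, for the linear problem with flat interface these norms are controlled by the initial values and the data. The force is measured in $L_6$, the divergence in $L_6(H^1_6)\cap H^1_6(\dot H_6^{-1})$,
the stress datum in $Y^1$, and the kinematic datum in $Y^0:=W_6^{11/12}(L_6)\cap L_6(W_6^{11/6})$. We apply this after multiplying by a cut-off function between $B_r$ and $B_R$, where $r<R\le R_0$.

Every term of highest order in the data carries a factor $\nabla h$ or $u$. In $Y^0$ we use $|fg|_{Y^0}\le C(|f|_{L_\infty}|g|_{Y^0}+|g|_{L_\infty}|f|_{Y^0})$.
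In $Y^1$ the coefficients are functions of $\nabla h$, bounded in $L_\infty(W^1_6)\cap C^{8/17}(L_\infty)$. So they act with norm $C\eta$, up to terms of lower order.
The products $\nabla^2h\,\nabla u$ are bounded in $L_6$ by $C|\nabla u|_{L_\infty}$, and the pressure commutator by $|\pi|_{L_6}$. Both are of lower order.
The time derivative of the commutator in the divergence is controlled by $|\partial_tu|_{L_2}$ and terms of lower order, as $L_2(\R^3)\subset\dot H_6^{-1}(\R^3)$.
Interpolating the terms of lower order between $n(R)$ and the assumed bounds, we arrive at
$$n(r)\le C\eta\,n(R)+C'(R-r)^{-m}.$$
Here $C$ depends only on the flat problem, and $C',m$ do not depend on $t$. For small $\eta$ the usual iteration over radii bounds $n(R_0/2)$ independently of $t$.
Away from the interface the same argument applies with the one-phase Stokes problem.
Thus $u(t)$ and $\Gamma(t)$ are bounded in $W_6^{5/3}$ and $W_6^{8/3}$. The interfaces converge in $C^2$, so they satisfy a uniform ball condition.
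By \cite[Corollary 4.4 and the proof of Theorem 7.1]{KPW}, the solutions starting from these states exist on a common time interval, and the lemma follows.
\end{proof}

\end{document}
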